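\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[cm]{fullpage}

\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{On ternary Egyptian fractions below the square-root barrier}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that, for every $n$, only $O(n^{1/2-1/330})$ fractions $m/n$ are sums of three unit fractions, and that all these fractions together have $O(n^{1/2-\delta})$ such representations, where $\delta>0$ is an absolute constant. In particular, the Erd\H os--Straus equation has $O(n^{1/2-\delta})$ solutions.
\end{abstract}

Let $A_k(n)$ be the number of positive integers $m$ for which the equation
\begin{equation}
\label{eq:main}
\frac mn=\frac1{m_1}+\cdots+\frac1{m_k}
\end{equation}
is solvable in positive integers $m_1,\ldots,m_k$, not necessarily distinct. For $k=3$ we also count the representations themselves, and put
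$$
F(n)=\#\left\{(m,m_1,m_2,m_3)\in\mathbb N^4:\ \frac mn=\frac1{m_1}+\frac1{m_2}+\frac1{m_3}\right\}.
$$
Both $A_k(n)$ and $F(n)$ are expected to be $n^{o(1)}$. Background can be found in \cite[D11]{Guy} and \cite{BGLPT}.

On average over primes, $A_3$ is rather well understood. Luca and Pappalardi \cite{LP} proved that
$$
x(\log x)^3\ll\sum_{p\le x}A_3(p)\ll x(\log x)^5,
$$
and Mond and Portier \cite{MP} lowered the upper bound to $x(\log x)^3(\log\log x)^2$. Much less is known for an individual denominator. Croot, Dobbs, Friedlander, Hetzel and Pappalardi \cite{CDFHP} proved in 2000 that $A_3(n)\le n^{1/2+o(1)}$. To our knowledge the exponent $1/2$ has not been improved since, even for primes. Our first result improves it for all $n$.

\begin{theorem}
\label{thm:A3}
We have $A_3(n)\ll n^{1/2-1/330}$.
\end{theorem}

For a fixed numerator $m$, Browning and Elsholtz \cite{BE} bounded the number of ternary representations of $m/n$ by $n^{2/3+o(1)}$. Elsholtz and Tao \cite{ET} obtained the exponent $3/5$ for the Erd\H os--Straus equation ($m=4$) with $n$ prime, and Elsholtz and Planitzer \cite{EP} extended this to all $m$ and $n$. We go below $1/2$, even after summing over all the numerators.

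\begin{theorem}
\label{thm:F}
There is an absolute constant $\delta>0$ such that $F(n)\ll n^{1/2-\delta}$. In particular, for every $n$ the equation
$$
\frac4n=\frac1x+\frac1y+\frac1z
$$
has $O(n^{1/2-\delta})$ solutions in positive integers.
\end{theorem}

The proof allows any $\delta<10^{-12}$. For longer sums, Lebowitz-Lockard and Souza \cite{LS} showed that $A_k(n)\le n^{1-2^{2-k}+o(1)}$. Here too we save a power of $n$.

\begin{theorem}
\label{thm:Ak}
Let $k\ge4$ and $\eta=2^{2-k}$. Then $A_k(n)\ll_k n^{1-\eta-\eta^3/100}$.
\end{theorem}

The obstacle at the exponent $1/2$ is visible in the representations
$$
\frac wp=\frac1a+\frac1b+\frac1{pab},\qquad\text{that is,}\qquad wab=p(a+b)+1,
$$
with $a,b,w$ all of size $\sqrt p$. Once one variable is fixed, the divisor bound leaves $p^{o(1)}$ choices for the others. To do better, one has to show that most values of $b$ give no solution at all. In other words, $pb+1$ should rarely have a divisor congruent to $-p$ modulo $b$.

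Lemma~\ref{lem:div} below is a general statement of this kind. For a single integer and a single residue class, the number of such divisors was bounded by Lenstra \cite{Len} and, using lattices, by Coppersmith, Howgrave-Graham and Nagaraj \cite{CHN}. In our range their argument has room to spare. We use that room to let the integer and the modulus vary together over a short interval, and we find that all the solutions from the interval lie on one curve of bounded degree. A second small unknown enters similar lattices in Howgrave-Graham's work \cite{HG}. We carry out the construction by the determinant method of Bombieri and Pila \cite{BP} and Heath-Brown \cite{HB}.

\section{Preliminaries}

Throughout, $\eps>0$ is arbitrarily small, implied constants may depend on $\eps$, and $n$ is large in terms of $\eps$. We write $x\sim X$ for $X\le x<2X$. By the \emph{divisor bound} we mean that a nonzero integer of size $n^{O(1)}$ has $O(n^\eps)$ factorizations into a bounded number of factors.

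The following parametrization is a variant of those in \cite{BGLPT,EP,LP}.

\begin{lemma}
\label{lem:par}
Suppose that \eqref{eq:main} holds with $k=3$ and $m_1\le m_2\le m_3$. Then there are a factorization $n=z_1z_2z_3d_0d_1d_2d_3$ and positive integers $a,b,c,w,g$ such that, putting
$$
\alpha=z_2z_3d_1,\qquad\beta=z_1z_3d_2,\qquad\gamma=z_1z_2d_3,
$$
we have
\begin{itemize}
\item[(i)] $wabc=\alpha a+\beta b+\gamma c$ and $\alpha a\ge\beta b\ge\gamma c$;
\item[(ii)] $\gcd(a,c)=\gcd(bc,\alpha)=1$;
\item[(iii)] $g\mid d_0w$ and $(m_1,m_2,m_3)=(gz_1d_2d_3bc,\ gz_2d_1d_3ac,\ gz_3d_1d_2ab)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $g=\gcd(m_1,m_2,m_3)$, let $y_1=\gcd(m_2,m_3)/g$, and define $y_2,y_3$ in the same way. The $y_i$ are pairwise coprime, so
$$
(m_1,m_2,m_3)=(gz_1y_2y_3,\ gz_2y_1y_3,\ gz_3y_1y_2),
$$
where the $z_i$ are pairwise coprime integers with $\gcd(z_i,y_i)=1$. Thus,
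$$
\frac mn=\frac{R}{gz_1z_2z_3y_1y_2y_3},\qquad\text{where}\qquad R=z_2z_3y_1+z_1z_3y_2+z_1z_2y_3.
$$
Since $R$ is coprime to $z_1z_2z_3$, we have $n=z_1z_2z_3n_0$ with $gy_1y_2y_3\mid n_0R$. Put $d_i=\gcd(y_i,n_0)$ for $i=1,2,3$, and write $n_0=d_0d_1d_2d_3$ and $(y_1,y_2,y_3)=(d_1a,d_2b,d_3c)$. Then $gabc\mid d_0R$ and $\gcd(abc,d_0)=1$. Hence $R=wabc$ with $g\mid d_0w$. This gives (i) and (iii), since $\alpha a,\beta b,\gamma c$ are proportional to $1/m_1,1/m_2,1/m_3$. Finally, (ii) holds because the $y_i$ are pairwise coprime and $bc$, being a divisor of $R$, is coprime to $z_2z_3$.
\end{proof}

There are $O(n^\eps)$ factorizations of $n$, and from now on we fix one. By a \emph{quadruple} we mean $(a,b,c,w)\in\mathbb N^4$ satisfying (i) and (ii). From (i),
\begin{equation}
\label{eq:size}
\alpha<wbc\le3\alpha\le3n.
\end{equation}
By (iii), each quadruple arises from $O(n^\eps)$ representations, and all of them have $m_1\ge bc$. Put
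$$
u=wbc-\alpha,\qquad e=(wab-\gamma)/z_3.
$$
Then $1\le u\le2n$. Also $e$ is a positive integer, because $c(wab-\gamma)=\alpha a+\beta b$ is a multiple of $z_3$ and $\gcd(c,z_3)=1$. The equation in (i) gives
\begin{align}
au&=\beta b+\gamma c,\label{eq:id1}\\
(wac-\beta)u&=\alpha\beta+\gamma wc^2,\label{eq:id2}\\
z_3eu&=\alpha\gamma+\beta wb^2.\label{eq:id3}
\end{align}
In particular, all the variables are $n^{O(1)}$, and $u$ together with any two of $b,c,w$ determines the quadruple. We have $\gamma wc^2\le\beta wbc\le3\alpha\beta$ and $\alpha\gamma<\gamma wbc\le\beta wb^2$. Since $z_1d_2\alpha\le n$, it follows that
\begin{equation}
\label{eq:sizes}
\alpha\beta+\gamma wc^2\le4n^2\qquad\text{and}\qquad eu\le2z_1d_2wb^2\le 6nb/c.
\end{equation}

We split the quadruples into $O((\log n)^4)$ \emph{boxes}
$$
b\sim B,\qquad c\sim C,\qquad w\sim W,\qquad u\sim U,
$$
where $B,C,W,U\ge1$ are powers of $2$ with $WBC\le3n$ and $U\le2n$. Let $\mathcal N$ be the number of quadruples in a given box. The first three bounds in the next lemma are of the type used in \cite{ET,EP}. The fourth uses a linearization modulo $b^2$, as in Lenstra's algorithm \cite{Len}.

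\begin{lemma}
\label{lem:elem}
We have
$$
\mathcal N\ll n^\eps\min\left\{BC,\ WC,\ \frac{nB}{CU},\ B+\frac n{BC}\right\}.
$$
\end{lemma}

\begin{proof}
The first two bounds follow from \eqref{eq:id1}, \eqref{eq:id2} and the divisor bound. By \eqref{eq:sizes} we have $e\le12nB/(CU)$. Given $e$, the equation $wab=z_3e+\gamma$ leaves $O(n^\eps)$ choices for $(w,a,b)$, and these determine $c$. This is the third bound.

For the fourth, fix $b$ and let $(e_0,u_0)$ come from one quadruple with this $b$. Every quadruple has $z_3e\equiv-\gamma$ and $u\equiv-\alpha\pmod b$, as well as $z_3eu\equiv\alpha\gamma\pmod{b^2}$. As $\gcd(z_3,b)=1$, we get
$$
(e,u)=(e_0+bx,\ u_0+by)\qquad\text{with}\qquad u_0x+e_0y\equiv0\pmod b.
$$
Since $\gcd(u_0,b)=1$, the points $(e,u)$ lie in a translate of a lattice of determinant $b^3$. They also lie in a rectangle of area $24nB/C$. The point $(e,u)$ determines $(wa,wc)$, and hence the quadruple, because $\gcd(a,c)=1$.

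If these points are not collinear, triangulating their convex hull shows that there are $O(1+n/(B^2C))$ of them. Otherwise the points $(wa,wc)$ are collinear too, so they satisfy a relation $r_1wa+r_2wc=r_0$ with integers $r_i$ of size $n^{O(1)}$ and $(r_1,r_2)\ne(0,0)$. If $r_0\ne0$, then $w\mid r_0$, and \eqref{eq:id3} leaves $O(n^\eps)$ quadruples. If $r_0=0$, then the coprime pair $(a,c)$ is determined, and so is $w$. Summing over $b\sim B$ finishes the proof.
\end{proof}

\section{Divisors in residue classes}

This section is independent of the previous one. Its aim is the following lemma, in which the divisor bound alone would give $O(n^\eps T)$.

\begin{lemma}
\label{lem:div}
Let $q,r$ be coprime positive integers with $r\le n$. Let $M\in\mathbb Z[t]$ have nonnegative coefficients and $M(0)>0$, and assume either that $\deg M\le1$, or that $\deg M=2$ and $q=1$. Let
$$
T=n^\theta,\qquad U=n^\kappa,\qquad V=n^\lambda,\qquad q=n^\chi,
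$$
where $\theta,\kappa,\lambda,\chi\in[0,3]$ and $\kappa+\lambda>0$. Suppose that $U\le2n$, that $M(T)\le4UV$, and that
$$
0\le\sigma\le\min\left\{\frac12,\ \theta+\chi-\frac{\kappa\lambda}{\kappa+\lambda}\right\}.
$$
Then the number of pairs of integers $(t,u)$ with
\begin{equation}
\label{eq:pairs}
t\sim T,\qquad u\sim U,\qquad u\mid M(t),\qquad u\equiv-r\pmod{qt}
\end{equation}
is
$$
\ll n^\eps\left(T^{1/2}+Tn^{-3\sigma^2/(8(1+\chi))}\right),
$$
where the implied constant depends only on $\eps$.
\end{lemma}

To prove it, put
$$
h=\frac{3\sigma^2}{4(1+\chi)}-\eps.
$$
If $h\le0$ or $T<4$, the divisor bound is enough. So we assume that $h>0$, whence $\sigma^2>\eps$, and that $H:=\min\{n^h,T/4\}\ge1$. Fix $t_0\in[T,2T)$ and let $\mathcal S$ be the set of pairs \eqref{eq:pairs} with $t_0\le t\le t_0+H$. We shall show that
\begin{equation}
\label{eq:strip}
\#\mathcal S\ll n^\eps H^{1/2}.
\end{equation}
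Since $O(T/H)$ such intervals cover $[T,2T)$, the lemma then follows after renaming $\eps$.

\subsection{The auxiliary curve}

We first show that $\mathcal S$ lies on a curve of bounded degree. Put
$$
l=\frac\kappa{\kappa+\lambda},\qquad j=1-l,\qquad S=\frac{2(1+\chi)}{3\sigma},\qquad I=S-\frac{1-l^2}2.
$$
Then $\kappa j=\lambda l=\kappa\lambda/(\kappa+\lambda)$. Also $1\le S\ll1$, and so $I\ge l$. Write $y^+=\max\{y,0\}$ and $y^-=\max\{-y,0\}$, and consider the polygon
$$
\mathcal P=\{(i,d)\in\mathbb R^2:\ -l\le d\le j,\quad d-j\le i\le I-d^-\}.
$$
Its area is $S$, and
\begin{equation}
\label{eq:moments}
\iint_{\mathcal P}d^+=\frac{Ij^2}2+\frac{j^3}6,\qquad
\iint_{\mathcal P}d^-=\frac{(I+j)l^2}2,\qquad
\iint_{\mathcal P}i^+=\frac{I^2-Il^2}2+\frac{l^3}6,\qquad
\iint_{\mathcal P}i^-=\frac16.
\end{equation}

Let $s$ be a large integer, to be chosen in terms of $\eps$. Until it is chosen, the constants in $O(s)$ and $O(s^2)$ depend only on $\eps$, while those in $\ll$ may also depend on $s$. The polygon $s\mathcal P$ contains $N=Ss^2+O(s)$ integer points. To each such point $(i,d)$ we attach the function
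$$
\phi_{i,d}(t,u)=u^{d^+}v^{d^-}t^{i^+}x^{i^-},\qquad\text{where}\qquad v=\frac{M(t)}u,\quad x=\frac{u+r}t.
$$
These are Laurent polynomials in $t,u$, and they take integer values on $\mathcal S$. The lowest power of $t$ in $\phi_{i,d}$ is $t^i$, with coefficient $M(0)^{d^-}u^d(u+r)^{i^-}$. For fixed $i$ these coefficients are linearly independent. Hence the $\phi_{i,d}$ are linearly independent.

Take any $N$ points of $\mathcal S$, and let $\Delta\in\mathbb Z$ be the determinant whose columns are the values of the $\phi_{i,d}$ at these points. We claim that $\Delta=0$.

We begin with an upper bound. For complex $t,u$ with $|t-t_0|\le T/2$ and $|u|=U$, we have $T/2\le|t|\le5T/2$, $v\ll V$ and $x\ll n/T$. Thus,
$$
\phi_{i,d}\ll Y_{i,d}:=U^{d^+}V^{d^-}T^{i^+}(n/T)^{i^-}.
$$
The exponents of $u$ in $\phi_{i,d}$ lie between $d$ and $d+i^-$, and therefore in $[-ls,js]$. By Cauchy's inequalities,
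$$
\phi_{i,d}(t,u)=Y_{i,d}\sum_{\mu\ge0}\ \sum_{-ls\le\nu\le js}c_{i,d,\mu,\nu}\left(\frac{2(t-t_0)}T\right)^{\mu}\left(\frac uU\right)^{\nu}\qquad\text{with}\qquad c_{i,d,\mu,\nu}\ll1.
$$
On $\mathcal S$ we have $0\le2(t-t_0)/T\le2H/T\le1/2$ and $1\le u/U<2$. Expand $\Delta$ by multilinearity, choosing a pair $(\mu,\nu)$ in each column. A term vanishes if two columns have the same pair. In the other terms each value of $\mu$ occurs at most $s+1$ times, so the sum of the chosen $\mu$'s is at least
$$
E_1:=\sum_{y=0}^{N-1}\left\lfloor\frac y{s+1}\right\rfloor=\frac{S^2s^3}2+O(s^2).
$$
There are $\ll(E+1)^N$ terms in which this sum equals $E$, and each is $\ll(2H/T)^E\prod Y_{i,d}$. Summing over $E\ge E_1$ and using \eqref{eq:moments}, we get
\begin{equation}
\label{eq:upper}
\Delta\ll(H/T)^{E_1}\prod_{i,d}Y_{i,d}\le n^{(L-(\theta-h)S^2)s^3/2+O(s^2)},
\end{equation}
where
$$
L=\kappa\left(Ij^2+\frac{j^3}3\right)+\lambda(I+j)l^2+\theta\left(I^2-Il^2+\frac{l^3}3\right)+\frac{1-\theta}3.
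$$

Next we show that
\begin{equation}
\label{eq:lower}
q^{E_2}\mid\Delta\qquad\text{for an integer}\qquad E_2\ge\left(I+\frac23-l^2\right)\frac{s^3}2+O(s^2).
\end{equation}
We may assume that $q>1$, so that $\deg M\le1$. Let $l_0=\lfloor ls\rfloor$. Since $u=tx-r$, we have
$$
u^{l_0}\phi_{i,d}=M(t)^{d^-}(tx-r)^{l_0+d}\,t^{i^+}x^{i^-}.
$$
As $l_0+d+i^-\le s$ and $d^-+i\le Is$, this is an integer combination of the monomials $t^\mu x^\nu$ with $0\le\nu\le s$ and $0\le\mu\le Is+\nu$. There are $(I+1/2)s^2+O(s)$ such monomials, and their exponents $\nu$ add up to $(I/2+1/3)s^3+O(s^2)$. A choice of $N$ of them omits $l^2s^2/2+O(s)$ monomials, each with $\nu\le s$. So the chosen exponents $\nu$ add up to at least $(I/2+1/3-l^2/2)s^3+O(s^2)$. On $\mathcal S$ we have $q\mid x$ and $\gcd(q,u)=1$. Multiplying each row of $\Delta$ by the corresponding $u^{l_0}$ and applying the Cauchy--Binet formula, we obtain \eqref{eq:lower}.

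If $\Delta\ne0$, then \eqref{eq:upper} and \eqref{eq:lower} give
\begin{equation}
\label{eq:contr}
1\ll n^{-\Omega s^3/2+O(s^2)},\qquad\text{where}\qquad\Omega=(\theta-h)S^2+\chi\left(I+\frac23-l^2\right)-L.
\end{equation}
Substituting $I=S-(1-l^2)/2$ and $\lambda l=\kappa j$, we find
\begin{align*}
\Omega&=-hS^2+(\theta+\chi-\kappa j)S-\frac13-\frac{\chi(3l^2-1)}6+\frac{\kappa j^3}6+\frac{\theta j^2(1+2l+3l^2)}{12}\\
&\ge-hS^2+\sigma S-\frac{1+\chi}3=\eps S^2\ge\eps.
\end{align*}
We now fix $s$, depending only on $\eps$, so that the exponent in \eqref{eq:contr} is at most $-1$. Then \eqref{eq:contr} is false for large $n$, which proves the claim.

The matrix of the values of the $\phi_{i,d}$ on $\mathcal S$ therefore has rank less than $N$. This is also true if $\#\mathcal S<N$. Its entries are integers of size $n^{O(1)}$. By Cramer's rule, some nontrivial combination of the $\phi_{i,d}$, with integer coefficients of size $n^{O(1)}$, vanishes on $\mathcal S$. Multiplying it by $(tu)^s$, we get a nonzero polynomial in $\mathbb Z[t,u]$ of degree $O(1)$, with coefficients of size $n^{O(1)}$, which vanishes on $\mathcal S$.

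\subsection{Points on the curve}

Let $P\in\mathbb Z[t,u]$ be one of the $O(1)$ nonconstant irreducible factors of this polynomial. Since the degree is bounded, the coefficients of $P$ also have size $n^{O(1)}$. To prove \eqref{eq:strip}, it suffices to show that $P$ has $O(n^\eps H^{1/2})$ zeros in $\mathcal S$.

\medskip

{\bf Case 1.} \textit{$P$ does not involve $u$.}

\medskip

There are $O(1)$ values of $t$, and each gives $O(n^\eps)$ divisors $u$ of $M(t)$.

\medskip

{\bf Case 2.} \textit{$P$ has degree $1$ in $u$.}

\medskip

The zeros satisfy $u=\rho(t)$ for some $\rho\in\mathbb Q(t)$, which we may assume to be nonzero. At the zeros in $\mathcal S$, the three rational functions
$$
\rho(t),\qquad M(t)/\rho(t),\qquad(\rho(t)+r)/t
$$
take integer values. Suppose that all three are polynomials. Then $\rho$ divides $M$ in $\mathbb Q[t]$, so it has no root in $[0,\infty)$, while $\rho(0)=-r<0$. Thus $\rho(t)<0$ for $t>0$, and $P$ has no zero in $\mathcal S$.

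Otherwise one of the three equals $G_1/G_2$, where $G_1,G_2\in\mathbb Z[t]$ are coprime polynomials of degree $O(1)$ with coefficients of size $n^{O(1)}$, and $G_2$ is not constant. If $G_2(t)\mid G_1(t)$, then $G_2(t)$ divides the resultant of $G_1$ and $G_2$, which is a nonzero integer of size $n^{O(1)}$. This leaves $O(n^\eps)$ values of $t$.

\medskip

{\bf Case 3.} \textit{$P$ has degree at least $2$ in $u$.}

\medskip

We follow the $p$-adic method of \cite{HB}. Write $P_u=\partial P/\partial u$. By B\'ezout's theorem, only $O(1)$ zeros of $P$ have $P_u=0$. At the other zeros in $\mathcal S$, the value of $P_u$ is a nonzero integer of size $n^{O(1)}$. So we can fix $O(1)$ primes $p\sim n^\eps H^{1/2}$ such that each of these values is coprime to at least one of the primes. For each $p$ there are $O(p)$ classes $(t,u)$ modulo $p$ with $P\equiv0$ and $P_u\not\equiv0$. It is enough to show that each class contains $O(1)$ zeros from $\mathcal S$.

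Let $(t_1,u_1)$ be one such zero. By Hensel's lemma, on the zeros in its class $u$ is given by a power series in $t-t_1$ with coefficients in $\mathbb Z_p$. Let $K=\lceil2/\eps\rceil$, and form the determinant of the $2K$ functions
$$
(t-t_1)^i,\qquad u(t-t_1)^i\qquad(0\le i<K)
$$
at any $2K$ zeros from $\mathcal S$ in the class. Since $p\mid t-t_1$, it is divisible by $p^{0+1+\cdots+(2K-1)}=p^{K(2K-1)}$. Its absolute value is at most $(2K)!\,H^{K(K-1)}(4n)^K$, which is smaller than this for large $n$. So it vanishes. Hence these zeros also satisfy a nonzero polynomial of bounded degree which has degree at most $1$ in $u$. That polynomial is coprime to $P$, and B\'ezout's theorem shows that there are $O(1)$ of them.

This proves \eqref{eq:strip}, and with it Lemma~\ref{lem:div}. \qed

\section{Upper bounds}

We return to the notation of Section 1. The function
$$
\psi(\omega)=\omega-\frac3{128}(3\omega-1)^2
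$$
is increasing on $[1/3,2/3]$, and satisfies $\psi(\omega)\ge3\omega/4$ there.

\begin{lemma}
\label{lem:small}
Let $1/3\le\omega\le2/3$. Every box with $BC\le n^\omega$ has $\mathcal N\ll n^{\psi(\omega)+\eps}$. Consequently, $O(n^{\psi(\omega)+\eps})$ of the representations counted by $F(n)$ have $\min\{m_1,m_2,m_3\}\le n^\omega$.
\end{lemma}

\begin{proof}
The second statement follows from the first by the remarks after Lemma~\ref{lem:par}. If $BC\le n^{1/3}$, the first statement follows from Lemma~\ref{lem:elem}. Since $\psi$ is increasing, we may therefore assume that $BC=n^\omega$.

If $B\ge C$, fix $c$ and put
$$
t=b,\qquad T=B,\qquad q=c,\qquad M(t)=\beta t+\gamma c.
$$
If $B<C$, fix $b$ and put $t=c$, $T=C$, $q=b$ and $M(t)=\gamma t+\beta b$. In both cases $\gcd(q,\alpha)=1$ and $\chi\le1$. By \eqref{eq:id1}, the pair $(t,u)$ satisfies \eqref{eq:pairs} with $r=\alpha$, and it determines the quadruple.

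Since $M(T)\le3nT$ and $T\ge2$, we may take $V=nT/U\ge1$ in Lemma~\ref{lem:div}. Then $\kappa+\lambda=1+\theta$ and $\theta+\chi\ge\omega$, so
$$
\theta+\chi-\frac{\kappa\lambda}{\kappa+\lambda}\ge\theta+\chi-\frac{1+\theta}4\ge\frac{3\omega-1+\chi}4=:\sigma.
$$
Here $(3\omega-1)(1+\chi)/4\le\sigma\le1/2$, and therefore
$$
\frac{3\sigma^2}{8(1+\chi)}\ge\frac3{128}(3\omega-1)^2.
$$
Summing the bound of Lemma~\ref{lem:div} over the $BC/T$ values of $q$, and using $T\ge(BC)^{1/2}$, we get $\mathcal N\ll n^\eps(n^{3\omega/4}+n^{\psi(\omega)})$.
\end{proof}

\subsection{The number of numerators}

We prove Theorem~\ref{thm:A3}. Take $\omega=1/2+1/330$. If $m/n$ has a representation whose denominators all exceed $n^\omega$, then $m\le3n^{1-\omega}$. The other numerators are counted by Lemma~\ref{lem:small}. Thus,
$$
A_3(n)\ll n^{1-\omega}+n^{\psi(\omega)+\eps}.
$$
Now $3\omega-1=28/55$, so
$$
\omega-\psi(\omega)=\frac{147}{24200}>\frac1{165}=2\omega-1.
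$$
Hence $\psi(\omega)<1-\omega$, and $A_3(n)\ll n^{1-\omega}=n^{1/2-1/330}$. \qed

\subsection{The number of representations}

We prove Theorem~\ref{thm:F}. Put $\delta_0=10^{-12}$. It suffices to show that every box has $\mathcal N\ll n^{1/2-\delta_0+\eps}$. In each case below we assume that the earlier cases do not apply.

\medskip

{\bf Case 1.} \textit{$BC\le n^{0.505}$.}

\medskip

Since $\psi(0.505)<0.499$, Lemma~\ref{lem:small} gives the required bound.

\medskip

{\bf Case 2.} \textit{One of $B$, $WC$ and $nB/(CU)$ is at most $n^{1/2-\delta_0}$.}

\medskip

Since now $n/(BC)<n^{0.495}$, Lemma~\ref{lem:elem} gives the required bound.

\medskip

For the boxes which are left, the inequality $WBC\le3n$ shows that
\begin{equation}
\label{eq:left}
n^{1/2-\delta_0}<WC\le3n^{1/2+\delta_0},\qquad B\le3n^{1/2+\delta_0},\qquad U<n^{1/2+\delta_0}B/C.
\end{equation}
We shall apply Lemma~\ref{lem:div} to the relation $u\mid\alpha\beta+\gamma wc^2$ from \eqref{eq:id2}, with $r=\alpha$ and $V=n^2/U$, after fixing either $c$ or $w$. If the fixed value occurs in some quadruple of the box, then the hypothesis $M(T)\le4UV$ follows from \eqref{eq:sizes}. As $\lambda=2-\kappa$, we have
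\begin{equation}
\label{eq:kl}
\frac{\kappa\lambda}{\kappa+\lambda}=\frac12-\frac{(1-\kappa)^2}2.
\end{equation}

\medskip

{\bf Case 3.} \textit{$W\ge n^{0.01}$.}

\medskip

By \eqref{eq:left} we have $B/C=B^2/(BC)\le9n^{0.495+2\delta_0}$, so $U\le9n^{0.995+3\delta_0}$ and $\kappa\le0.996$. Fix $c$ and take
$$
t=w,\qquad T=W,\qquad q=c,\qquad M(t)=\alpha\beta+\gamma c^2t.
$$
Then $\chi\le1$ and $\theta+\chi\ge1/2-\delta_0$. The quantity \eqref{eq:kl} is at most $1/2-8\cdot10^{-6}$, so we may take $\sigma=7\cdot10^{-6}$. Since $3\sigma^2/16>9\delta_0$, summing over $c$ gives
$$
\mathcal N\ll n^\eps WC\left(W^{-1/2}+n^{-9\delta_0}\right)\ll n^{1/2-8\delta_0+\eps}.
$$

\medskip

{\bf Case 4.} \textit{$W<n^{0.01}$.}

\medskip

Now \eqref{eq:left} gives $C>n^{0.49-\delta_0}$ and $U\le3n^{0.51+3\delta_0}$, so $\kappa\le0.52$. Fix $w$ and take
$$
t=c,\qquad T=C,\qquad q=1,\qquad M(t)=\alpha\beta+\gamma wt^2.
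$$
The quantity \eqref{eq:kl} is at most $0.3848$, so we may take $\sigma=1/10$. Summing over $w$ gives
$$
\mathcal N\ll n^\eps WC\left(C^{-1/2}+n^{-3/800}\right)\ll n^{1/2-\delta_0+\eps}.
$$
This completes the proof of Theorem~\ref{thm:F}. \qed

\subsection{Longer sums}

We prove Theorem~\ref{thm:Ak} by inserting Lemma~\ref{lem:small} into the dissection of \cite{LS}. Implied constants may now depend on $k$. Put
$$
\eta_1=\eta+\frac{\eta^3}{100},\qquad X_i=n^{2^{i-1}\eta_1},\qquad X=X_{k-2}=n^{1/2+\eta^2/200},
$$
so that $X_1\cdots X_{i-1}=X_in^{-\eta_1}$. Consider a solution of \eqref{eq:main} with $m_1\le\cdots\le m_k$.

Suppose first that $m_i>X_i$ for some $i\le k-2$, and take the least such $i$. There are at most $X_in^{-\eta_1}$ choices for $m_1,\ldots,m_{i-1}$, and each confines $m$ to an interval of length $kn/X_i\ge1$. This gives $O(n^{1-\eta_1})$ numerators.

Otherwise there are at most $Xn^{-\eta_1}$ choices for $m_1,\ldots,m_{k-3}$. Fix one and put $n_1=nm_1\cdots m_{k-3}$. The last three terms of \eqref{eq:main} add up to a fraction with denominator $n_1$, and $m_{k-2}\le X$. We have $n\le n_1\le Xn^{1-\eta_1}\le n^2$, so $X\le n_1^{2/3}$ and $X^3/n_1\ge n^\eta$. By Lemma~\ref{lem:small}, with $n_1$ in place of $n$, the number of choices for the last three terms is
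$$
\ll n^\eps X\exp\left(-\frac3{128}\cdot\frac{(\log(X^3/n_1))^2}{\log n_1}\right)\le Xn^{-3\eta^2/256+\eps}.
$$
Altogether this gives $O(X^2n^{-\eta_1-3\eta^2/256+\eps})$ numerators. Since $X^2=n^{1+\eta^2/100}$ and $3/256>1/100$, this is also $O(n^{1-\eta_1})$. \qed

\medskip

These results remain far from the conjectured bound $n^{o(1)}$, and we have not tried to optimize the exponents. The very small value of $\delta$ in Theorem~\ref{thm:F} is dictated by Case 3 of its proof. There $u$ may be close to $M(t)^{1/2}$ while the modulus is close to $M(t)^{1/4}$, so Lemma~\ref{lem:div} has almost no room. It would be interesting to treat that range differently, and to bound $F(n)$ with the exponent of Theorem~\ref{thm:A3}.

\end{document}
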